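# Learning polynomial threshold functions with nearly linear error under adversarial contamination

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time proper learner for degree-$d$ polynomial threshold functions (PTFs) from a sample in which an $\eta$ fraction of the examples have been replaced adversarially. For fixed $d$ its error is $\eta\log^{O(d)}(1/\eta)+\varepsilon$, under the Gaussian distribution and under the uniform distribution on the hypercube. The Gaussian case answers a question of Diakonikolas, Kane, Kontonis, Liu and Zarifis. On the hypercube, the best previous bound was $\eta^{1/25}$, for halfspaces only. The learner follows a vector field that is aligned with the target: the mean of a filtered set of misclassified examples.

## 1. Introduction

A degree-$d$ PTF is a function $f=\operatorname{sgn}(P)$, where $P$ is a real polynomial of degree at most $d$ in $n$ variables and $\operatorname{sgn}(0)=1$. An *$\eta$-corrupted sample* is produced by drawing $m$ independent examples $(x,f(x))$ with $x\sim\mu$. An adversary inspects them and replaces at most $\eta m$ of them by arbitrary labelled points. This is the nasty noise, or strong contamination, model. The learner outputs $\hat f$, whose error is $\Pr_\mu[\hat f\ne f]$. Error $\Omega(\eta)$ is unavoidable in general.

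### Previous results

Under adversarial label noise, polynomial regression achieves optimal error, but the exponent of $n$ in its running time grows with $1/\varepsilon$ [KKMS]. The following results have running time polynomial in $n$ and $1/\varepsilon$.

* **Gaussian distribution.** Halfspaces can be learned with error $O(\eta)$ [ABL, DKS]. For degree $d$, Diakonikolas, Kane and Stewart [DKS] obtained $\tilde O_d(\eta^{1/(d+1)})$. The best bound is $O_{c,d}(\eta^{1-c})$ for every fixed $c>0$, due to Diakonikolas, Kane, Kontonis, Liu and Zarifis [DKKLZ]. Their learner is improper, and they write: "Achieving error $\tilde O_d(\mathrm{opt})$ or $O_d(\mathrm{opt})$ is left as an open question."
* **Hypercube.** Chandrasekaran, Klivans, Stavropoulos and Vasilyan [CKSV] obtained error $\eta^{\Omega(1)}$ for halfspaces, with stated exponent $1/25$. For $d\ge2$, dimension-independent error bounds follow from [DK], but to our knowledge no bound of the form $\eta^{\Omega_d(1)}$ was known.
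* **Log-concave distributions, label noise.** Recent work learns general halfspaces with error $\tilde O(\eta)$ [DKM] and $O(\eta)$ [Zhe]. These papers cover neither the hypercube nor general PTFs of degree $d\ge 2$.

### New results

Fix $d\ge1$. For $0<\alpha\le1$ put
$$\ell(\alpha)=\max\{100d,\lceil\ln(1/\alpha)\rceil\},\qquad \beta(\alpha)=\ell(\alpha)^{126d}.$$

**Theorem 1.** *Let $\mu$ be the standard Gaussian on $\mathbb R^n$ or the uniform distribution on $\{\pm1\}^n$, and let $N=\binom{n+d}{d}$. There is an algorithm with sample size and running time $\operatorname{poly}(N,1/\varepsilon)$ that, given an $\eta$-corrupted sample of a degree-$d$ PTF, outputs a degree-$d$ PTF whose error is at most*
$$1025\,\eta\,\beta(\eta)+\varepsilon=\tilde O_d(\eta)+\varepsilon$$
*with probability at least $0.98$. The algorithm is not given $\eta$.*

This achieves the $\tilde O_d$ bound asked for in [DKKLZ], with a proper learner. On the hypercube it is new for every $d\ge1$. The improvement is asymptotic as $\eta\to0$, and we have not optimized the exponent $126d$.

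Both cases follow from one theorem. A *degree-$d$ source* is a random vector $z=\Phi(x)\in\mathbb Z^N$ such that:

* $x$ is uniform on some cube $\{\pm1\}^r$;
* each coordinate of $\Phi$ is a polynomial of degree at most $d$;
* $z_1=1$ and $\|z\|_1\le B$ always, where $B\ge\max(N,4)$.

**Theorem 2.** *Halfspaces $\operatorname{sgn}(w\cdot z)$ over any degree-$d$ source can be properly learned from an $\eta$-corrupted sample to error $1025\,\eta\beta(\eta)+\varepsilon$, with probability at least $0.99$. The sample size and running time are $\operatorname{poly}(N,d,\log B,1/\varepsilon)$. The algorithm is not given $\Phi$, $r$ or $\eta$.*

The algorithm also certifies its own output, so it is a testable learner in the sense of [RV].

**Corollary 3.** *There is a $\operatorname{poly}(\binom{n+d}{d},1/\varepsilon)$-time algorithm that takes samples from an arbitrary distribution on $\{\pm1\}^n\times\{\pm1\}$ and either rejects or outputs a degree-$d$ PTF. If the marginal is uniform, it rejects with probability at most $0.01$. For every distribution, with probability at least $0.98$ it either rejects or has error $\tilde O_d(\mathrm{opt})+\varepsilon$, where $\mathrm{opt}$ is the error of the best degree-$d$ PTF.*

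We do not obtain error $O_d(\eta)$ in Theorem 1. Section 8 shows that in the generality of Theorem 2 this is impossible under the randomized Exponential Time Hypothesis.

### Approach

We start from the gradient alignment principle of Wang, Zarifis and Diakonikolas [WZD]. To find a target vector, it suffices to have a vector field that is aligned with it. The field need not be the gradient of any objective, so it can be designed for the problem.

Our field at a hypothesis $w$ is the mean of $yz$ over a chosen set $A$ of examples $(z,y)$ that $w$ misclassifies. Every uncorrupted term correlates positively with the target $w^*$. Corrupted terms cannot reverse the total if the fourth moment of each linear form on $A$ is bounded by a small multiple of its squared second moment. The resulting alignment holds in a metric that changes with $w$, so we follow the field with the ellipsoid method, as in learning from counterexamples [MT].

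The main work is to show that *every* subset of density $\alpha$ of the sample contains such a set $A$, of at least half its size, with moment ratio $\operatorname{polylog}(1/\alpha)$. We find $A$ with a sum-of-squares filter of the kind used in robust estimation [DKKLMS, HL, KSS]. To bound what the filter removes, we restrict its whole run to a random cube of dimension $\operatorname{polylog}(1/\alpha)$ and count dimensions there.

## 2. Preliminaries

For $F:\{\pm1\}^r\to\mathbb R$, let $F^{=j}$ and $F^{\le j}$ be its Fourier parts of degree $j$ and of degree at most $j$. Norms of such functions refer to the uniform measure. We use the following standard forms of hypercontractivity [OD, Chapter 9], for $0\le\sigma\le 1$ and $q\ge2$:
$$\sum_j\sigma^j\|F^{=j}\|_2^2\le\|F\|_{1+\sigma}^2,\qquad \|F\|_q\le (q-1)^{\deg F/2}e^{\deg F}\|F\|_1. \tag{1}$$
We also use the following theorem of Barak, Brandão, Harrow, Kelner, Steurer and Zhou [BBH+].

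**(SoS)** For a multilinear polynomial $Q$ of degree at most $J$, the expression $9^J(\mathbb EQ^2)^2-\mathbb EQ^4$ is a sum of squares of quadratic forms in the coefficients of $Q$.

A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $8$ in $u\in\mathbb R^N$, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}P^2\ge0$ whenever $\deg P\le4$. In particular, Cauchy–Schwarz holds for polynomials of degree at most $4$.

For a quadratic form $Q(u)$, we say that $\tilde{\mathbb E}$ *satisfies* $Q\le1$ if $\tilde{\mathbb E}[QP^2]\le\tilde{\mathbb E}[P^2]$ whenever $\deg P\le3$. It then also satisfies $Q'\le1$ for every quadratic form $Q'\le Q$, because $Q-Q'$ is a sum of squares.

Finally, $1-t\le-\ln t$ gives, for matrices $0\prec Y\preceq X$,
$$\operatorname{tr}\big(X^{-1}(X-Y)\big)\le\ln\det X-\ln\det Y. \tag{2}$$

## 3. The structural theorem

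In this section, $\Phi$ is any map of degree at most $d$ on $\{\pm1\}^r$, and $p(x)=u\cdot\Phi(x)$. The functional $\tilde{\mathbb E}$ acts on $u$, while $\mathbb E$ denotes ordinary expectation. Fix an integer $\ell\ge100d$ and set
$$k=\ell^6,\quad J=21d,\quad L=\ell^{4J},\quad\gamma=10\ell^{-J},\quad\beta=\ell^{126d}=100L/\gamma^2 .$$
Call $h:\{\pm1\}^r\to\mathbb R$ *admissible* if $0\le h\le e^\ell$ and $\mathbb Eh\le1$.

**Theorem 4.** *Let $h$ be admissible and let $S_1\supseteq\dots\supseteq S_T$ be subsets of the cube. For each $t$, let $\tilde{\mathbb E}_t$ be a pseudo-expectation satisfying $\mathbb E[h1_{S_t}p^2]\le1$. Put*
$$\tau_t(x)=\tilde{\mathbb E}_t\,p(x)^4,\qquad c=\sum_t1_{S_t}\tau_t.$$
*If $c\le\Lambda$ everywhere, then*
$$\mathbb E[hc]\le\frac{\beta T}{100}+\frac{\Lambda}{50}.$$

### A random small cube

We hash the variables, as in Peres's proof of the noise stability of halfspaces (see [OD, Chapter 5]). Choose $\pi:[r]\to[k]$ and $\chi\in\{\pm1\}^r$ uniformly and independently. For $\xi\in\{\pm1\}^k$ define
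$$x(\xi)_i=\chi_i\,\xi_{\pi(i)}.$$
For fixed $\xi,\xi'$, the point $x(\xi)$ is uniform. The products $x(\xi)_i\,x(\xi')_i$ are independent of each other and of $x(\xi)$, and have mean $\rho=\xi\cdot\xi'/k$. Taking $\xi,\xi'$ independent and uniform, we get
$$\mathcal T(F):=\mathbb E\big[F(x(\xi))F(x(\xi'))\big]=\sum_j\mathbb E[\rho^j]\,\|F^{=j}\|_2^2 .$$

**Lemma 5.** *Let $h$ be admissible, let $\tilde{\mathbb E}$ satisfy $\mathbb E[hp^2]\le1$, and let $v=\tilde{\mathbb E}\,\mathbb E[hp^4]$. Then*
$$\tilde{\mathbb E}\,\mathcal T(hp^2)\le\sqrt{Lv}+\gamma v .$$

*Proof.* **High degrees.** Hoeffding's inequality gives $\Pr[|\rho|>\ell^{-2}]\le2e^{-\ell^2/2}$. So for $j>J$,
$$\mathbb E\rho^j\le\ell^{-J}\ell^{-j}+2e^{-\ell^2/2}.$$
Let $G$ be any real function on the cube, and put $F=hG$ and $a=1+1/\ell$. Since $h^a\le eh$ and $\mathbb Eh\le1$,
$$\|F\|_a^2\le\big(e\,\mathbb E[h|G|^a]\big)^{2/a}\le e^2\,\mathbb E[hG^2],\qquad\|F\|_2^2\le e^\ell\,\mathbb E[hG^2].$$
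Also $e^{\ell-\ell^2/2}\le\ell^{-J}$, since $J\le0.21\ell$ and $\ell\ge100$. Using (1) with $\sigma=1/\ell$, and $e^2+2\le10$, we obtain
$$\mathcal T(hG)\le\|(hG)^{\le J}\|_2^2+\gamma\,\mathbb E[hG^2].$$
The difference of the two sides is a nonnegative quadratic form in the values of $G$, hence a sum of squares of linear forms. We may therefore substitute $G=p^2$ and apply $\tilde{\mathbb E}$. This gives
$$\tilde{\mathbb E}\,\mathcal T(hp^2)\le\tilde{\mathbb E}Z+\gamma v,$$
where $q=(hp^2)^{\le J}$ and $Z=\mathbb E q^2=\mathbb E[hp^2q]$.

**Low degrees.** The coefficients of $q$ are quadratic in $u$, so $Z$ is quartic. Let $Y=\tilde{\mathbb E}Z^2$. The function $H(x)=\tilde{\mathbb E}\,q(x)^4$ is nonnegative and has degree at most $4J$ in $x$. By (SoS), $\|H\|_1\le9^JY$. Hölder's inequality and (1) give
$$\tilde{\mathbb E}\,\mathbb E[hq^4]=\mathbb E[hH]\le\|h\|_{\ell/(\ell-1)}\|H\|_\ell\le e\cdot\ell^{2J}e^{4J}9^JY\le LY .$$
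Next,
$$\mathbb E[hp^2]\,\mathbb E[hp^2q^2]-Z^2=\tfrac12\,\mathbb E_{x,x'}\Big[h(x)h(x')\big(p(x)p(x')(q(x)-q(x'))\big)^2\Big]$$
is a sum of squares of quartics in $u$. Moreover, $\mathbb E[hp^2q^2]$ is a sum of squares of cubics. The constraint $\mathbb E[hp^2]\le1$ and Cauchy–Schwarz now give
$$Y\le\tilde{\mathbb E}\,\mathbb E[hp^2q^2]\le\sqrt{v\cdot LY}.$$
Thus $Y\le Lv$, and $\tilde{\mathbb E}Z\le\sqrt Y\le\sqrt{Lv}$. ∎

### Proof of Theorem 4

Round $h$ down to a multiple of $1/100$. This preserves the hypotheses and lowers $\mathbb E[hc]$ by at most $\Lambda/100$. For the rounded function put
$$h_t=h1_{S_t},\qquad h_{T+1}=0,\qquad v_t=\mathbb E[h_t\tau_t].$$
It suffices to prove $\sum_tv_t\le(\beta T+\Lambda)/100$.

Fix $\pi$ and $\chi$, and regard functions of $x$ as functions of $\xi$. Let $\psi(\xi)\in\{\pm1\}^{N_0}$ list the multilinear monomials of degree at most $d$ in $\xi$, so that $N_0\le\min(2k^d,2^k)$. Then $p$ is a linear combination of the entries of $\psi$, with coefficients linear in $u$. Define
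$$C_t=\mathbb E_\xi[h_t\psi\psi^\top],\qquad \operatorname{lev}_t(\xi)=\psi(\xi)^\top C_t^+\psi(\xi),$$
where $C_t^+$ is the pseudoinverse.

If $h_t(\xi)>0$, then $\psi(\xi)$ lies in the range of $C_t$, and $\operatorname{lev}_t(\xi)$ is the least $\lambda$ with $\psi(\xi)\psi(\xi)^\top\preceq\lambda C_t$. The matrices $C_t$ decrease, so $\operatorname{lev}_t(\xi)$ is nondecreasing in $t$ as long as $h_t(\xi)>0$.

**Step 1: total leverage is small.** We use the determinant argument familiar from online leverage scores [CMP].

The matrices $X_t=100\cdot2^kC_t$ are integral and positive semidefinite, with trace at most $\Theta=100\cdot4^ke^\ell$. The product of the nonzero eigenvalues of $X_t$ is a positive integer. Each nonzero eigenvalue is therefore at least $\omega=\Theta^{1-N_0}$, and hence $X_t^+\preceq2(X_t+\omega I)^{-1}$. By (2) and telescoping,
$$
\begin{aligned}
\sum_t\mathbb E_\xi[(h_t-h_{t+1})\operatorname{lev}_t]
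&=\sum_t\operatorname{tr}\big(X_t^+(X_t-X_{t+1})\big)\\
&\le2N_0\ln(1+\Theta/\omega)\le 2N_0^2\ln(2\Theta)\le4N_0^2k\le16\ell^{12d+6}.
\end{aligned}
$$
For each $\xi$, bound $\operatorname{lev}_t(\xi)$ by its value at the last $t$ with $h_t(\xi)>0$. Since $c\le\Lambda$,
$$\sum_th_t\tau_t\operatorname{lev}_t\le\Lambda\sum_t(h_t-h_{t+1})\operatorname{lev}_t .$$
Let $D_t=\mathbb E_{\pi,\chi,\xi}[h_t\tau_t\operatorname{lev}_t]$. We have shown
$$\sum_tD_t\le16\ell^{12d+6}\Lambda. \tag{3}$$

**Step 2: a large fourth moment forces large leverage.** If $h_t(\xi)>0$, then
$$\operatorname{lev}_t(\xi)\,\mathbb E_{\xi'}[h_t(\xi')p(\xi')^2]-p(\xi)^2$$
is a nonnegative quadratic form in $u$. Multiply it by $p(\xi)^2$ and apply $\tilde{\mathbb E}_t$. This yields $\tau_t\le\operatorname{lev}_t\cdot\kappa_t$, where
$$\kappa_t(\xi)=\tilde{\mathbb E}_t\big[p(\xi)^2\,\mathbb E_{\xi'}[h_t(\xi')p(\xi')^2]\big]\ge0 .$$
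Averaging over $\pi,\chi,\xi$ gives $\mathbb E[h_t\kappa_t]=\tilde{\mathbb E}_t\mathcal T(h_tp^2)$. By Cauchy–Schwarz and Lemma 5,
$$v_t^2\le\Big(\mathbb E\big[h_t\sqrt{\tau_t\operatorname{lev}_t}\,\sqrt{\kappa_t}\big]\Big)^2\le D_t\big(\sqrt{Lv_t}+\gamma v_t\big).$$
So either $v_t\le L/\gamma^2=\beta/100$, or $v_t\le2\gamma D_t$. By (3),
$$\sum_tv_t\le\frac{\beta T}{100}+320\,\ell^{6-9d}\Lambda\le\frac{\beta T+\Lambda}{100}.\qquad∎$$

## 4. The filter

Set
$$W=(2B)^{N+2},\quad\nu=\frac1{4W^2},\quad\Gamma=\lceil N\log_2(1+B^2/\nu)\rceil,\quad R=10\Gamma,\quad\Lambda=2R^2 .$$
The numbers $\Gamma$, $R$ and $\Lambda$ are $\operatorname{poly}(N,\log B)$.

The input is a number $\beta\ge1$ and a multiset $A_0$ of $s$ integer vectors with $\|z\|_1\le B$. For $A\subseteq A_0$ write
$$\langle\varphi\rangle_A=\frac1s\sum_{z\in A}\varphi(z),\qquad M(A)=\nu I+\langle zz^\top\rangle_A .$$
The normalization is always by $s$.

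**Filter.** Start with $A=A_0$ and give each point a counter equal to $0$. Repeat the following round.

1. Set $M=M(A)$. Delete from $A$ all $z$ with $z^\top M^{-1}z>R$.
2. If the remaining set fails $M(A)\succeq M/2$, start the next round.
3. Among pseudo-expectations satisfying $u^\top Mu\le1$, find one that maximizes $\langle\tau\rangle_A$ to additive error $1$, where $\tau(z)=\tilde{\mathbb E}(u\cdot z)^4$. If $\langle\tau\rangle_A\le\beta$, return $A$.
4. Add $\tau(z)$ to the counter of each $z\in A$. Delete the points whose counters are at least $R^2$.

Steps 1 and 2 are the outlier removal of [BFKV, DV].

Step 3 is a semidefinite program of size $N^{O(1)}$. Its feasible set is bounded, since $M\succeq\nu I$ implies $\tilde{\mathbb E}\|u\|^{2j}\le\nu^{-j}$ for $j\le4$. The uniform distribution on $[-\frac1{2NB},\frac1{2NB}]^N$ gives a strictly feasible point of polynomial bit length. So an exactly feasible rational solution of the required accuracy can be found in polynomial time [GLS].

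Call a round *scoring* if it reaches Step 4. Let $T$ be the number of scoring rounds, and let $M_t,\tilde{\mathbb E}_t,\tau_t$ be the objects used in the $t$-th one.

Once a run is fixed, its deletion rules can be applied to any $z\in\mathbb R^N$. Let $S_t$ be the set of $z$ that survive these rules until Step 3 of the $t$-th scoring round. The sets $S_t$ are nested, and at that step $A=A_0\cap S_t$. Put $c=\sum_t1_{S_t}\tau_t$, the final value of the counter.

**Lemma 6.** *On every input, the following hold.*

1. *We have $0\le c\le\Lambda$ on $\mathbb R^N$, and $\beta T\le\Lambda$.*
2. *There are at most $\Gamma+\Lambda+1$ rounds, and Step 1 deletes at most $s/10$ points in total.*
3. *The output satisfies $\langle(u\cdot z)^4\rangle_A\le8\beta\,(u^\top M(A)u)^2$ for all $u\in\mathbb R^N$.*

*Proof.* (1) If $z\in S_t$, then $zz^\top\preceq RM_t$. So $\tilde{\mathbb E}_t$ satisfies $(u\cdot z)^2/R\le1$, and
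$$\tau_t(z)\le R\,\tilde{\mathbb E}_t(u\cdot z)^2\le R^2.$$
A counter is below $R^2$ before its last increment, so $c\le2R^2=\Lambda$. Each scoring round adds more than $\beta$ to $\langle c\rangle_{A_0}$, so $\beta T\le\Lambda$.

(2) The quantity $\log_2\det M(A)$ never increases, and it falls by at most $\Gamma$ in total. Each failure of Step 2 lowers it by at least $1$. Together with part 1, this bounds the number of rounds. By inequality (2), deleting $j$ points in Step 1 lowers $\ln\det M(A)$ by at least $Rj/s$. So at most $s\Gamma/R=s/10$ points are deleted there.

(3) On return, the optimum in Step 3 is at most $\beta+1\le2\beta$. Evaluation at any $u$ with $u^\top Mu=1$ is a feasible pseudo-expectation, and $M\preceq2M(A)$. ∎

## 5. The filter keeps half of every dense subset

**Proposition 7.** *Draw $m\ge\operatorname{poly}(N,\log B,1/\varepsilon)$ independent points from a degree-$d$ source. With probability at least $0.995$, the following holds for all $\alpha\in[\varepsilon/4,1]$ and all inputs $A_0$ of size $s=\alpha m$ simultaneously.*

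*If $A_0$ consists of a sub-multiset $U$ of the sample and at most $s/100$ other points, then the filter with parameter $\beta=\beta(\alpha)$ keeps at least $s/2$ points.*

*Proof.* The subset $U$ is arbitrary, so we first replace it by a density on the cube. We use the duality argument behind the dense model theorem [RTTV].

**Uniform convergence.** To a run of the filter associate the vector $\varphi$ of test functions
$$1,\qquad c(z)/\Lambda,\qquad 1_{S_t}(z)\,(M_t^{-1/2}z)_i\,(M_t^{-1/2}z)_j/R\quad(t\le T,\ i,j\le N).$$
All of them take values in $[-1,1]$.

Consider all sets $\{z:\lambda\cdot\varphi(z)>\theta\}$, over all runs and all real $\lambda,\theta$. Such a set is specified by $\lambda$, $\theta$, and the matrices $M^{-1/2}$ and quartics $\tau$ of at most $\Gamma+\Lambda+1$ rounds. It therefore has $D=\operatorname{poly}(N,\log B)$ real parameters, and membership is decided by $\operatorname{poly}(N,\log B)$ arithmetic operations and comparisons.

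A class with $D$ parameters whose membership test uses $D'$ such operations has VC dimension $O(DD')$ [GJ]. Our class thus has VC dimension $\operatorname{poly}(N,\log B)$, independently of $m$ and $\alpha$.

Put $\zeta=1/(100NR)$. By the VC theorem, with probability at least $0.995$ every set in the class has empirical frequency within $\varepsilon\zeta/4\le\alpha\zeta$ of its probability. Assume this from now on.

**A density that models $U$.** Fix $A_0$ and its run. Regard functions of $z$ as functions on the cube through $\Phi$. For $\|\lambda\|_1\le1$, integrating over $\theta\in[0,1]$ gives
$$\frac1m\sum_{z\in U}\lambda\cdot\varphi(z)\le\frac1m\sum_{z\in\text{sample}}(\lambda\cdot\varphi(z))_+\le\mathbb E(\lambda\cdot\varphi)_++\alpha\zeta .$$
The function $\lambda\mapsto\mathbb E(\lambda\cdot\varphi)_+$ is the support function of the compact convex set
$$\big\{\mathbb E[a\varphi]\ :\ a:\{\pm1\}^r\to[0,1]\big\}.$$
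By separation, this set contains a point $\mathbb E[a\varphi]$ within $\ell_\infty$-distance $\alpha\zeta$ of $\frac1m\sum_{z\in U}\varphi(z)$. With $h=a/(2\alpha)$, we have
$$\big\|2\,\mathbb E[h\varphi]-\langle\varphi\rangle_U\big\|_\infty\le\zeta. \tag{4}$$

**Applying Theorem 4.** Take $\ell=\ell(\alpha)$. Then $h\le e^\ell$, and the constant test in (4) gives $\mathbb Eh\le1$. So $h$ is admissible.

We have $\langle1_{S_t}zz^\top\rangle_U\preceq M_t$, because $U\cap S_t$ is part of the set from which $M_t$ was computed. The quadratic tests in (4) therefore give
$$2M_t^{-1/2}\,\mathbb E[h1_{S_t}\Phi\Phi^\top]\,M_t^{-1/2}\preceq(1+NR\zeta)I\preceq2I .$$
Thus $\mathbb E[h1_{S_t}p^2]\le u^\top M_tu$, and $\tilde{\mathbb E}_t$ satisfies $\mathbb E[h1_{S_t}p^2]\le1$. Theorem 4 and Lemma 6(1) give $\mathbb E[hc]\le0.03\Lambda$.

By (4), $\langle c\rangle_U\le0.07\Lambda$. The points outside $U$ contribute at most $0.01\Lambda$, so $\langle c\rangle_{A_0}\le0.08\Lambda$. Every point deleted in Step 4 has $c\ge\Lambda/2$, so there are at most $0.16s$ such points. Step 1 deletes at most $0.1s$ more. ∎

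## 6. The aligned field and the learner

Now let the points carry labels $y\in\{\pm1\}$, which the filter ignores. Write $\|u\|_M=(u^\top Mu)^{1/2}$.

**Lemma 8 (alignment).** *Suppose the filter returns $A$ with $|A|\ge s/2$, and let $g=\langle yz\rangle_A$. Suppose $\|w^*\|_2\le W$, and $y\,w^*\!\cdot z\ge1$ for all but at most $s/(512\beta)$ points of $A$. Then*
$$g\cdot w^*\ge\frac{\|w^*\|_{M(A)}}{16\sqrt\beta}>0 .$$

Cauchy–Schwarz gives $\|g\|_{M(A)^{-1}}\le1$. So this is a normalized alignment inequality, like that of [WZD], with parameter $1/(16\sqrt\beta)$ in the metric $M(A)$.

*Proof.* Let $X=y\,w^*\!\cdot z$ and $\sigma^2=\langle X^2\rangle_A$. At least $s/4$ points have $X\ge1$, so $\sigma^2\ge1/4\ge\nu\|w^*\|_2^2$. Hence $\|w^*\|_{M(A)}^2\le2\sigma^2$, and Lemma 6(3) gives $\langle X^4\rangle_A\le32\beta\sigma^4$. By Hölder's inequality,
$$\langle|X|\rangle_A\ge\frac{\sigma^3}{\langle X^4\rangle_A^{1/2}}\ge\frac{\sigma}{\sqrt{32\beta}} .$$
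By Cauchy–Schwarz, the exceptional points contribute at most $\sigma/\sqrt{512\beta}$ to $\langle|X|\rangle_A$. Therefore
$$g\cdot w^*=\langle X\rangle_A\ge\frac{\sigma}{\sqrt{32\beta}}-\frac{2\sigma}{\sqrt{512\beta}}=\frac{\sigma}{\sqrt{128\beta}}\ge\frac{\|w^*\|_{M(A)}}{16\sqrt\beta}.\qquad∎$$

**The learner.** Take $m$ to be a sufficiently large power of two, of size $\operatorname{poly}(N,\log B,1/\varepsilon)$. An input point that is not an integer vector with $z_1=1$ and $\|z\|_1\le B$ must be corrupted. Replace it by $(1,0,\dots,0)$.

For each $\alpha\in\{1,\frac12,\frac14,\dots\}$ with $\alpha\ge\varepsilon/4$, put $s=\alpha m$. Run the central-cut ellipsoid method from the ball of radius $W$. At the current centre $w$, do the following.

1. If $\operatorname{sgn}(w\cdot z)$ misclassifies fewer than $s$ examples, record $w$ and end this run.
2. Otherwise apply the filter, with parameter $\beta(\alpha)$, to any $s$ misclassified examples. If it keeps fewer than $s/2$, declare a *filter failure* and end this run.
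3. Let $g=\langle yz\rangle_A$. If $g=0$, end this run. Otherwise cut with the halfspace $\{w':g\cdot w'\ge g\cdot w\}$.

Also end the run when the ellipsoid has smaller volume than the unit ball. This takes $O(N^2\log W)$ iterations, each with polynomial bit complexity [GLS, Theorem 3.2.1]. After all runs, output the recorded vector with the fewest mistakes, or $0$ if none was recorded.

**Lemma 9.** *Suppose some halfspace misclassifies at most $\eta m$ input examples, and $\alpha\ge512\,\eta\beta(\alpha)$. Then the run for $\alpha$ either records a vector or declares a filter failure.*

*Proof.* Consider the system of inequalities $y\,w\cdot z\ge1$ over the examples that the given halfspace classifies correctly. It is feasible: since $z_1=1$, we can increase the first coefficient slightly and then rescale.

By Cramer's rule and Hadamard's inequality, the system has a solution $w_0$ with $\|w_0\|_\infty\le(2B)^N$. The unit ball centred at $2Bw_0$ consists of solutions of norm at most $W$.

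Every $w^*$ in this ball meets the hypotheses of Lemma 8, because $\eta m\le s/(512\beta(\alpha))$. Also $g\cdot w\le0$, because $w$ misclassifies every point of $A$. So, unless the filter fails,
$$g\cdot w^*>0\ge g\cdot w .$$
Thus $g\ne0$, and each cut retains the whole ball. The run cannot end by the volume rule. ∎

**Proof of Theorem 2.** With probability at least $0.99$, the conclusion of Proposition 7 holds, and the error of every halfspace on the clean sample is within $\varepsilon/2$ of its true error.

Let $\alpha$ be the least integer power of two that is at least $\max\{\varepsilon/4,\,512\eta\beta(\eta)\}$. Then
$$\alpha\le\varepsilon/2+1024\eta\beta(\eta).$$
If $\alpha>1$, the claimed bound is trivial. Otherwise $\alpha\ge\eta$ implies $\beta(\alpha)\le\beta(\eta)$, so Lemma 9 applies. Since $\eta m\le\alpha m/100$, Proposition 7 excludes a filter failure in this run.

The output therefore makes fewer than $\alpha m$ mistakes on the input, and fewer than $(\alpha+\eta)m$ on the clean sample. Its true error is at most
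$$\alpha+\eta+\varepsilon/2\le1025\eta\beta(\eta)+\varepsilon.\qquad∎$$

## 7. Proofs of Theorem 1 and Corollary 3

**Hypercube.** Apply Theorem 2 with $\Phi(x)$ the vector of monomials of degree at most $d$.

**Gaussian distribution.** Let $K$ be an even integer. For $x\sim\mathcal N(0,I_n)$, let $\bar x$ be obtained by rounding each coordinate to the nearest multiple of $2/K$. We need two facts.

First, every degree-$d$ PTF $f=\operatorname{sgn}(P)$ satisfies
$$\Pr[f(x)\ne f(\bar x)]\le nd/K. \tag{5}$$
To see this, round one coordinate at a time. With the other coordinates fixed, $P$ is either identically zero or has at most $d$ roots. The sign can change only in the second case, and only if the coordinate is within $1/K$ of a root. This has probability at most $d/K$.

Second, let $x'$ have independent coordinates, each equal to $1/K$ times a sum of $K^2$ independent uniform signs. A binomial variable with standard deviation $\sigma$ is within total variation distance $O(1/\sigma)$ of the rounded normal with the same mean and variance [CGS, Theorem 7.1]. Hence
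$$d_{\rm TV}(\bar x,x')=O(n/K). \tag{6}$$

The monomials of degree at most $d$ in $Kx'$ form a degree-$d$ source with $B=NK^{2d}$. Halfspaces in these features are degree-$d$ PTFs. We round the input points and run the algorithm of Theorem 2 on these features, with accuracy $\varepsilon/2$.

Its sample size $m\ge1/\varepsilon$ depends only polylogarithmically on $K$. So we can choose $K=\operatorname{poly}(N,1/\varepsilon)$ with $mnd/K$ below any prescribed constant.

By (5) and (6), the rounded clean sample can be coupled with $m$ independent examples $(x',f(x'))$ so that they coincide with probability at least $0.99$. Thus, with probability at least $0.98$, the output has error at most $1025\eta\beta(\eta)+\varepsilon/2$ under $x'$. By (6), and by (5) applied to both $f$ and $\hat f$, its Gaussian error is larger by at most $O(nd/K)\le\varepsilon/2$. This proves Theorem 1. ∎

**Proof of Corollary 3.** Run the hypercube learner, and reject if any filter failure occurs. The filter ignores labels. So for a uniform marginal, Proposition 7 bounds the probability of rejection.

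Now take any distribution. By Markov's inequality, with probability at least $0.99$ the best PTF errs on at most an $\eta=100\,\mathrm{opt}$ fraction of the sample. With probability at least $0.99$, all PTFs have empirical error within $\varepsilon/2$ of their true error.

Suppose both events hold and the algorithm does not reject. We may assume $\eta\le1$, and we read $\eta\beta(\eta)$ as $0$ when $\eta=0$. Lemma 9 makes no distributional assumption. With $\alpha$ chosen as in the proof of Theorem 2, it bounds the error by
$$\alpha+\varepsilon/2\le1024\eta\beta(\eta)+\varepsilon=\tilde O_d(\mathrm{opt})+\varepsilon.\qquad∎$$

## 8. A constant factor is impossible in Theorem 2

**Proposition 10.** *Assume that 3SAT on $v$ variables has no randomized $2^{o(v)}$-time algorithm. Then for some constant $d$, no proper learner running in time $\operatorname{poly}(N,\log B,1/\varepsilon)$ achieves error $O(\eta)+\varepsilon$ over all degree-$d$ sources.*

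*Proof.* There is a polynomial-time reduction from 3SAT to approximating Hitting Set within a logarithmic factor [RS]. We combine it with the standard encoding of Hitting Set by halfspaces [HSV].

Given nonempty subsets of $[n]$, label each basis vector $e_i$ negative. Take $n+1$ positive copies of $0$ and of the indicator vector of each set.

A hitting set $H$ gives a halfspace with $|H|$ mistakes: use threshold $0$, weight $n$ on $H$, and weight $-1$ elsewhere. Conversely, an affine halfspace with at most $n$ mistakes accepts $0$ and every indicator vector. It must then accept some $e_i$ from each set, so its mistakes give a hitting set.

The list has $Q\le v^a$ points, for an absolute integer constant $a$. Let $d=2a$ and $k=\lceil dQ^{1/d}\rceil=O(\sqrt v)$, so that $\binom kd\ge Q$. Index the points as $z_S$ by the $d$-subsets $S\subseteq[k]$, padding with positive copies of $0$. For uniform $x\in\{0,1\}^k$, define the degree-$d$ source
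$$\Phi(x)=\Big(1,\ \big(\textstyle\sum_ix_i-d\big)^2,\ \sum_Sz_S\prod_{i\in S}x_i\Big).$$
Give the indicator vector of $S$ the label of $z_S$, and label every other $x$ positive.

A large weight on the second coordinate classifies all those other points correctly, without affecting the points of Hamming weight $d$. So the minimum number of mistakes on the cube equals the minimum hitting set size, $\mathrm{OPT}$.

By Markov's inequality, with probability at least $0.99$ a random labelled sample is a $(100\,\mathrm{OPT}/2^k)$-corrupted sample of an optimal halfspace. With $\varepsilon=2^{-k}$, the supposed learner finds a halfspace with $O(\mathrm{OPT})$ mistakes, and hence a hitting set of size $O(\mathrm{OPT})$. It takes time $2^{O(\sqrt v)}$, a contradiction. ∎

Whether error $O_d(\eta)$ is achievable in polynomial time for the two distributions of Theorem 1 remains open, apart from the known case of Gaussian halfspaces.

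## References

* [ABL] P. Awasthi, M. F. Balcan, P. Long. The power of localization for efficiently learning linear separators with noise. *J. ACM*, 2017.
* [BBH+] B. Barak, F. Brandão, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. STOC 2012.
* [BFKV] A. Blum, A. Frieze, R. Kannan, S. Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. FOCS 1996.
* [CGS] L. Chen, L. Goldstein, Q.-M. Shao. *Normal Approximation by Stein's Method*. Springer, 2011.
* [CKSV] G. Chandrasekaran, A. Klivans, K. Stavropoulos, A. Vasilyan. A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. arXiv:2511.07244.
* [CMP] M. Cohen, C. Musco, J. Pachocki. Online row sampling. APPROX 2016.
* [DK] I. Diakonikolas, D. Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). STOC 2019.
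* [DKKLMS] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
* [DKKLZ] I. Diakonikolas, D. Kane, V. Kontonis, S. Liu, N. Zarifis. Super non-singular decompositions of polynomials and their application to robustly learning low-degree PTFs. STOC 2024; arXiv:2404.00529.
* [DKM] I. Diakonikolas, D. Kane, M. Ma. Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961.
* [DKS] I. Diakonikolas, D. Kane, A. Stewart. Learning geometric concepts with nasty noise. STOC 2018.
* [DV] J. Dunagan, S. Vempala. Optimal outlier removal in high-dimensional spaces. *JCSS*, 2004.
* [GJ] P. Goldberg, M. Jerrum. Bounding the Vapnik–Chervonenkis dimension of concept classes parameterized by real numbers. *Machine Learning*, 1995.
* [GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
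* [HL] S. Hopkins, J. Li. Mixture models, robustness, and sum of squares proofs. STOC 2018.
* [HSV] K.-U. Höffgen, H.-U. Simon, K. Van Horn. Robust trainability of single neurons. *JCSS*, 1995.
* [KKMS] A. Kalai, A. Klivans, Y. Mansour, R. Servedio. Agnostically learning halfspaces. *SIAM J. Comput.*, 2008.
* [KSS] P. Kothari, J. Steinhardt, D. Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.
* [OD] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge, 2014.
* [MT] W. Maass, G. Turán. How fast can a threshold gate learn? In *Computational Learning Theory and Natural Learning Systems*, 1994.
* [RS] R. Raz, S. Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. STOC 1997.
* [RTTV] O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan. Dense subsets of pseudorandom sets. FOCS 2008.
* [RV] R. Rubinfeld, A. Vasilyan. Testing distributional assumptions of learning algorithms. STOC 2023.
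* [WZD] P. Wang, N. Zarifis, J. Diakonikolas. Efficient optimization on the Euclidean sphere: Riemannian gradient alignment as a unifying principle. arXiv, September 2026.
* [Zhe] Z. Zheng. Proper agnostic learning of affine halfspaces under log-concave marginals. arXiv:2611.04344.
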